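\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{op}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Ot}{\widetilde{O}}

\title{DISTANCE LABELS UNDER ANY NUMBER OF EDGE FAILURES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{fault-tolerant distance labeling} gives a bit string to each vertex and edge of a graph $G$, so that the distance between $s$ and $t$ after deleting an edge set $F$ can be estimated from the strings of $s$, $t$ and $F$ alone. Its \emph{stretch} is the approximation factor of the estimate. In earlier schemes with short labels for general graphs, either the stretch or the label size grows with the number of failures. We show that neither has to. For every $k$, every $n$-vertex graph has deterministic labels of $\Ot(n^{1/k})$ bits that give stretch $O(k^6)$ for \emph{all} edge sets $F$. In particular, size and stretch can both be polylogarithmic. The proof builds a generating set of the cycle space in which every edge lies in few members and every cycle is a sum of members of small total length.
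\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with $n$ vertices and with positive integer edge lengths bounded by a polynomial in $n$. (Section~\ref{sec:prelim} fixes the terminology.) We want to attach a short label to each vertex and each edge. A decoder that does not know $G$ then receives the labels of two vertices $s,t$ and of a set $F$ of failed edges, and has to estimate $\dist_{G-F}(s,t)$. The scheme has \emph{stretch} $\alpha$ if the estimate always lies between this distance and $\alpha$ times this distance.

Without failures, stretch $2k-1$ is possible with $\Ot(n^{1/k})$ bits, and stretch $\alpha$ requires $n^{\Omega(1/\alpha)}$ bits \cite{TZ}. Failures were first handled in special classes: Courcelle and Twigg \cite{CT} treated bounded treewidth, and Abraham, Chechik and Gavoille \cite{ACG} treated planar graphs. For general graphs, Dory and Parter \cite{DP} gave randomized labels of $\Ot(n^{1/k})$ bits. Their stretch is linear in $|F|$, as it is for the earlier centralized oracle of Chechik, Langberg, Peleg and Roditty \cite{CLPR}. Haeupler, Long, Roeyskoe and Saranurak \cite{HLRS} recently made the stretch independent of $|F|$. However, their scheme needs a bound $f\ge|F|$ in advance, and its labels are longer by a factor $f^4$. To our knowledge, it remained open whether the number of failures can be removed from both bounds at once. We show that it can.

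\begin{thm}\label{thm:main}
For every integer $k\ge1$, one can compute in deterministic polynomial time labels of $\Ot(n^{1/k})$ bits for the vertices and edges of $G$ with the following property. For all $s,t\in V$ and every $F\subseteq E$, the labels of $s$, $t$ and the edges of $F$ determine a value $\delta$ with
\[
 \dist_{G-F}(s,t)\ \le\ \delta\ \le\ O(k^6)\cdot\dist_{G-F}(s,t).
\]
This value can be found in time $\Ot((|F|+1)\,n^{1/k})$.
\end{thm}

So labels of $n^{\varepsilon}$ bits give constant stretch, and polylogarithmic labels give stretch $O(\log^6n)$, however many edges fail. By the lower bound above, this trade-off is optimal up to a polynomial in the stretch and polylogarithmic factors in the size. Table~\ref{tab} compares the results. When the factor $f^4$ is negligible, \cite{HLRS} has the better exponent of $k$, and we do not match that exponent.

\begin{table}[ht]
\centering
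\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Scheme} & \textbf{Stretch} & \textbf{Label size} & \textbf{Deterministic}\\ \hline\hline
Dory and Parter \cite{DP} & $O(kf)$ & $\Ot(n^{1/k})$ & no\\ \hline
Haeupler et al.\ \cite{HLRS} & $O(k^4)$ & $\Ot(f^4n^{1/k})$ & yes\\ \hline
Theorem~\ref{thm:main} & $O(k^6)$ & $\Ot(n^{1/k})$ & yes\\ \hline
\end{tabular}
\caption{Distance labels for general graphs with up to $f$ failed edges.}
\label{tab}
\end{table}

Our approach comes from the study of the \emph{basis number} \cite{Sch}. This is the least $c$ such that the cycle space has a basis in which every edge has \emph{charge} at most $c$, that is, lies in at most $c$ members. Bazargani, Biedl, Bose, Maheshwari and Miraftab \cite{BBBMM} bounded it for several classes of 1-planar graphs. They cover the graph by simple pieces that share a tree, take the union of generating sets of the pieces, and control the charges when edges are replaced by paths. We apply this method to general graphs. Our pieces are auxiliary graphs made of grids, any two overlapping pieces share a tree, and their edges are replaced by short paths.

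The basis number is always $O(\log^2n)$ by work of Freedman and Hastings \cite{FH}, and Knauer \cite{Kna} improved this to $O(\log n)$. Long, Pettie and Saranurak \cite{LPS} used such bases to obtain $O(\log^2n)$-bit labels for \emph{connectivity} under edge failures. Low charge alone does not bound the length of a detour. For that, short cycles must also be short sums of generators, and our construction achieves this.

\begin{thm}\label{thm:generate}
For every $k\ge1$, the cycle space of $G$ has a generating set of charge $\Ot(n^{1/k})$ such that every Eulerian subgraph of length $L$ is a sum of members of total length $O(k^6\log n)\cdot L$.
\end{thm}

Several further ideas are borrowed. The routing in Section~\ref{sec:routing} is a version of the length-constrained expander decompositions of Haeupler, R\"acke and Ghaffari \cite{HRG}, and we analyze it with a counting lemma of Bodwin, Haeupler, Hershkowitz and Tan \cite{BHHT}. Hierarchies of such decompositions also underlie \cite{HLRS}. Splitting a shortest path at vertices near the failures is a common step in this area \cite{ACG,HLRS}. The parity argument in Lemma~\ref{lem:detour} follows Tim\'ar \cite{Tim}. Our grids resemble two-dimensional range trees and serve the same purpose as the sparse cones used for quantum codes \cite{YCHLW}. The only result that we use without proof is Lemma~\ref{lem:cover}.

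Section~\ref{sec:operations} collects the graph operations that we need. Section~\ref{sec:main} builds the generating sets and the labels, and Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

The graph $G$ is simple and has $n\ge2$ vertices. Auxiliary graphs may have parallel edges but have no loops. We write $\ell$ for length, and $\Ot$ hides factors polylogarithmic in $n$.

\paragraph{Small quantities.}
Fix an integer $k$ with $1\le k=O(\log n)$. Call a quantity \emph{small} if it is at most $n^{O(1/k)}(\log n)^{O(1)}$, with constants independent of $k$. The product of two small quantities is small. It suffices to prove both theorems with ``small'' in place of $\Ot(n^{1/k})$, since we can then replace $k$ by a constant multiple of $\min\{k,\lceil\log n\rceil\}$.

\paragraph{Cycle space and charge.}
We add edge sets by symmetric difference. The \emph{cycle space} consists of the \emph{Eulerian} edge sets, those in which all degrees are even. Within a sum, a walk stands for the set of edges that it traverses an odd number of times. Thus a closed walk is Eulerian, and a walk from $x$ to $y\ne x$ has odd degree exactly at $x$ and $y$. The length of a walk counts all traversals.

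The \emph{charge} of an edge in an indexed family of walks is the number of members that traverse it. The charge of the family is the largest charge of an edge.

\paragraph{Tree covers.}
We use the following theorem of Awerbuch and Peleg.

\begin{lem}[\cite{AP}]\label{lem:cover}
Given an $n$-vertex graph with positive edge lengths and a number $r>0$, one can find in deterministic polynomial time a family of rooted subtrees such that
\begin{enumerate}
\item in each tree, every path to the root has length at most $2kr$;
\item every ball of radius $r$ is contained in the vertex set of some tree; and
\item every vertex lies in $O(kn^{1/k})$ trees.
\end{enumerate}
\end{lem}

Keeping one tree for each ball, we may assume that there are at most $n$ trees.

\section{Operations and Charges}\label{sec:operations}

We need four operations: replacing edges by paths, deleting edges, adding shortcuts, and coning off a family of vertex sets. The first is a variant of the edge replacement in \cite[Section~3]{BBBMM}. Suppose that the vertices of a graph $\Gamma$ are mapped to vertices of a graph $H$, and that each edge of $\Gamma$ is given a path of $H$, its \emph{route}, between the images of its ends. Replacing edges by routes turns walks of $\Gamma$ into walks of $H$. The following is immediate.

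\begin{fact}\label{fact:replace}
This replacement preserves closed walks and sums. If the routes have charge at most $c$, then a family of charge $c'$ becomes a family of charge at most $cc'$.
\end{fact}

The next lemma explains why generating sets help after edge deletions. A detour can be found among the generators that contain a deleted edge.

\begin{lem}\label{lem:detour}
Let $X$ be a set of edges of a graph $H$, and let $P$ be a walk from $x$ to $y$ in $H-X$. Suppose that $P=\sum_{A\in\cA}A+\sum_{B\in\cB}B$, where $\cA$ is a family of walks and $\cB$ is a family of closed walks. Then $H-X$ has an $xy$-path in which every edge lies on a member of $\cA$, or on a member of $\cB$ that traverses an edge of $X$.
\end{lem}

\begin{proof}
We may assume $x\ne y$. Drop from the sum all members of $\cB$ that avoid $X$, and call the remaining sum $Z$. Then $Z+P$ is Eulerian and disjoint from $X$. So $Z$ is disjoint from $X$, and its only vertices of odd degree are $x$ and $y$. Hence $Z$ contains an $xy$-path.
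\end{proof}

We now add shortcuts, so that only walks with few edges need to be considered.

\begin{lem}\label{lem:links}
One can find in polynomial time a family of paths in $G$, called \emph{links}, that has small charge and includes every single edge, such that the following holds. Any two vertices $x,y$ in the same component are joined by a concatenation of at most $2k$ links of total length at most $8k\dist_G(x,y)$.
\end{lem}

\begin{proof}
First consider one rooted subtree of $G$, and let $a=\lceil n^{1/k}\rceil$. Put a token on every vertex other than the root. In a \emph{round}, we visit these vertices from the bottom up. If the current vertex holds fewer than $a$ tokens, they all move to its parent. Otherwise they stop, and are replaced by one new token that waits there for the next round. Tokens that reach the root disappear.

In each round, fewer than $a$ tokens cross any edge, and the number of tokens drops by a factor of at least $a$. So none is left after $k$ rounds. Make a link of every nontrivial path that a token travels within one round. These links have charge at most $ka$, and every path to the root is a concatenation of at most $k$ of them.

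Do this in all trees given by Lemma~\ref{lem:cover}, for each power of two $r$ between $1$ and $2\ell(E)$, and add the single edges. There are $O(\log n)$ values of $r$, so the charge is small. Given $x\ne y$, choose $r$ with $\dist_G(x,y)\le r<2\dist_G(x,y)$. Some tree for this $r$ contains $x$ and $y$, and the walk through its root has length at most $4kr$.
\end{proof}

The last operation provides our pieces. A \emph{name} is a word of length $k$ over an alphabet with $b$ letters. Identify the vertices with distinct names, ordered lexicographically. For a nonempty word $\alpha$, let $\alpha^-$ be $\alpha$ without its last letter.

\begin{defn}\label{def:prefix}
Let $(U_a)_{a\in I}$ be nonempty vertex sets, indexed by distinct names. For $u\in U_a$, we say that $(u,a)$ \emph{occupies} a pair of words $(\alpha,\beta)$ if $\alpha$ is a prefix of $u$ and $\beta$ is a prefix of $a$. Empty prefixes are allowed.

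The \emph{prefix graph} of the family has the occupied pairs as nodes. It joins $(\alpha,\beta)$ to $(\alpha^-,\beta)$ and to $(\alpha,\beta^-)$ whenever these are defined. Its \emph{squares} are the cycles
\[
 (\alpha,\beta),\ (\alpha^-,\beta),\ (\alpha^-,\beta^-),\ (\alpha,\beta^-).
\]
The \emph{representative} of a node is the least vertex $u$ such that some $(u,a)$ occupies it.
\end{defn}

\begin{lem}\label{lem:prefix}
The prefix graph has the following properties.
\begin{enumerate}
\item The squares have charge at most $b+1$.
\item If a vertex $v$ lies in $\mu$ of the sets, then at most $(2b+2)(k+1)^2\mu$ edges have an end represented by $v$.
\item For $a\in I$, a node $(\alpha,a)$ is represented by the least vertex of $U_a$ with prefix $\alpha$.
\item For $u\in U_a$, the nodes occupied by $(u,a)$ form a grid whose boundary is the sum of $k^2$ squares. The boundary has four sides with $k$ edges each: the side $\tau(u)$ where $\beta$ is empty, which does not depend on $a$; the side $\sigma(a)$ where $\alpha$ is empty, which does not depend on $u$; the side $\pi(a,u)$ where $\beta=a$; and the side where $\alpha=u$, whose nodes are all represented by $u$.
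\end{enumerate}
\end{lem}

\begin{proof}
The edge between $(\alpha,\beta)$ and $(\alpha^-,\beta)$ can lie only in the square defined by $(\alpha,\beta)$ and in those defined by $(\alpha,\beta c)$ for a letter $c$. The other edges are symmetric, which proves (1). A node represented by $v$ is occupied by one of $\mu$ pairs $(v,a)$. Each such pair occupies $(k+1)^2$ nodes, and each node has degree at most $2b+2$. This proves (2). Parts (3) and (4) follow directly from the definition, since a name is a prefix of no other name.
\end{proof}

\section{Distance labels from generating sets}\label{sec:main}

Most of this section proves the next proposition. We state it for \emph{weights}, which will later be obtained by rescaling lengths. Call a walk \emph{light} if it has weight at most $8k$.

\begin{prop}\label{prop:light}
Let $H$ be a graph with $n$ vertices and $n^{O(1)}$ edges, each of weight at least~$1$. One can find in polynomial time a family $\cB$ of closed walks, and a family $\cA_v$ of walks for each vertex $v$, such that:
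\begin{enumerate}
\item $\cB$ has small charge, each $|\cA_v|$ is small, and each of these walks has $O(k^4)$ edges;
\item every light walk from $x$ to $y$ is a sum of members of $\cB\cup\cA_x\cup\cA_y$ of total weight $O(k^6)$;
\item every light closed walk is a sum of members of $\cB$ of total weight $O(k^6)$.
\end{enumerate}
\end{prop}

Edges of weight more than $8k$ play no role, so we delete them. Let $m$ be the number of remaining edges; we may assume $m\ge1$. Until the proposition is proved, distances refer to weights.

\subsection{Further definitions}\label{sec:defs}

Put $d=\lfloor\log_2m\rfloor+1$. A \emph{hierarchy} is a chain of edge sets
\[
 E(H)=E_0\supseteq E_1\supseteq\dots\supseteq E_d.
\]
The \emph{level} of an edge is the largest $i$ for which it lies in $E_i$. Let $V_i$ be the set of ends of edges in $E_i$. These sets decrease with $i$.

For $0\le i<d$, apply Lemma~\ref{lem:cover} to $H-E_{i+1}$ with $r=8k$. The vertex sets of the trees are the \emph{clusters of level $i$}. The \emph{terminals} of such a cluster $S$ are the vertices of $T_S=S\cap V_i$. We discard clusters without terminals, and we regard clusters of different levels as distinct. Any two vertices in a cluster of level $i$ have distance at most $D=32k^2$ in $H-E_{i+1}$. Each vertex lies in at most $\omega$ clusters altogether, where $\omega=O(dkn^{1/k})$ does not depend on the hierarchy.

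Let $b=\lceil(nd+m)^{1/k}\rceil$, which is small. There are then enough names to give distinct ones to the vertices, and distinct ones to all edges and clusters. A cluster $S$ of level $i$ has two kinds of \emph{partners} $a$, each with a set $U_a\subseteq T_S$:
\begin{itemize}
\item every cluster $S'$ that shares a terminal with $S$, including $S$ itself, with $U_{S'}=T_S\cap T_{S'}$;
\item every edge $e=xy$ of $E_i$ with both ends in $S$, with $U_e=\{x,y\}$.
\end{itemize}
Let $\Gamma_S$ be the prefix graph of this family. We map its nodes to their representatives, and we need a route for each of its edges. An edge whose ends have the same representative gets the trivial route. Any other edge is a \emph{request of level $i$} between the two representatives.

By Lemma~\ref{lem:prefix}(2), a vertex $v\in V_i$ is an end of at most
\begin{equation}\label{eq:requests}
 \omega(2b+2)(k+1)^2\bigl(\omega+\deg_{E_i}(v)\bigr)\ \le\ \Delta\deg_{E_i}(v)
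\end{equation}
requests of level $i$, where $\Delta=\omega(\omega+1)(2b+2)(k+1)^2$ is small. No vertex outside $V_i$ is an end of such a request.

\subsection{Routing properties}\label{sec:routing}

We want a hierarchy whose requests have routes of low weight and small charge. Whenever routing fails, we will move the overloaded edges to a higher level. The following lemma limits the number of edges moved. We include its proof from \cite{BHHT} for completeness.

\begin{lem}[\cite{BHHT}]\label{lem:matchings}
Let $Z_1,\dots,Z_t$ be matchings on a set of $p$ points. Suppose that no edge of any $Z_j$ has its ends joined by a walk of at most $2k$ edges from later matchings. Then $\sum_j|Z_j|\le kp(2p)^{1/k}$.
\end{lem}

\begin{proof}
Call a walk \emph{increasing} if it has exactly $k$ edges and their matchings have strictly increasing indices. Suppose that two different increasing walks have the same first point and the same last point. Remove their common initial part. They now begin with different edges at one point, and these edges have different indices. The ends of the earlier one are joined by at most $2k-1$ later edges, a contradiction. So there are at most $p^2$ increasing walks.

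Every set of at least $kp/2$ edges contains an increasing walk. Indeed, place a walker on each point, go through the edges of the set in order of index, and let each edge swap the walkers at its ends. At least $kp$ steps are taken, so some walker takes at least $k$. By repeatedly deleting an edge of an increasing walk, we see that any $z'$ edges contain at least $z'-kp/2$ increasing walks.

Let $z=\sum_j|Z_j|$; we may assume $z\ge kp$. Keep each edge independently with probability $\theta=kp/z$. Taking expectations gives $\theta^kp^2\ge\theta z-kp/2\ge p/2$, and the bound follows.
\end{proof}

\begin{lem}\label{lem:routing}
One can find in polynomial time a hierarchy with $E_d=\emptyset$, and a route of weight at most $2kD=64k^3$ for each of its requests, such that the family of all routes has small charge.
\end{lem}

\begin{proof}
Put $\kappa=\lceil32k^2D\Delta(4m)^{1/k}\rceil$, which is small. Begin with $E_1=\dots=E_d=\emptyset$.

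Compute the clusters and requests of the current hierarchy, and route the requests of each level $i$ in rounds. Suppose that $q$ requests of level $i$ are unrouted at the start of a round. During the round, call an edge \emph{full} once $\kappa$ routes of this round use it. As long as it is possible, give an unrouted request a path of weight at most $2kD$ in $H-E_{i+1}$ that avoids the full edges. The round \emph{succeeds} if it routes at least $q/2$ requests.

If all rounds succeed, we stop. Each level then has $O(\log n)$ rounds, so the routes have charge $O(d\kappa\log n)$. If a round fails, let $X$ be its set of full edges. Add $X$ to each of $E_1,\dots,E_{i+1}$, discard all routes, and start again with the new hierarchy.

Consider a failure at level $i$. The ends of every unrouted request have distance at most $D$ in $H-E_{i+1}$ before $X$ is added, and more than $2kD$ afterwards. In particular $E_{i+1}$ grows, so the process stops after at most $dm$ failures. It remains to show that $E_d$ is empty at the end.

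A \emph{port} of $E_i$ is a pair $(v,e)$ where $v$ is an end of $e\in E_i$. By \eqref{eq:requests}, we can assign the request ends at each vertex to its ports so that no port receives more than $\Delta$. More than $q/2$ requests are unrouted in the failed round. Choosing greedily among them gives a matching $Z$ on the ports with $|Z|\ge q/(4\Delta)$. Fewer than $q/2$ routes were found in the round, and each has at most $2kD$ edges. Hence
\[
 |X|\ \le\ qkD/\kappa\ \le\ 4kD\Delta|Z|/\kappa .
\]

Take these matchings for all failures at level $i$, in order of time. They satisfy the hypothesis of Lemma~\ref{lem:matchings}. Indeed, $H-E_{i+1}$ only loses edges. So the ends of each later request are within distance $D$ right after the present failure, and $2k$ such requests cannot join vertices at distance more than $2kD$.

From now on, let $E_0,\dots,E_d$ denote the final sets. All the matchings of level $i$ lie on the $2|E_i|$ ports of $E_i$. Thus the sets $X$ from failures at level $i$ have total size at most
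\[
 \frac{4kD\Delta}{\kappa}\cdot2k|E_i|(4m)^{1/k}\ \le\ \frac{|E_i|}{4}.
\]
Only failures at levels $i\ge j$ add edges to $E_{j+1}$, so $|E_{j+1}|\le\frac14\sum_{i\ge j}|E_i|$. We deduce $|E_{j+1}|\le|E_j|/2$ by downward induction on $j$. The cases above $j$ give $\sum_{i>j}|E_i|\le2|E_{j+1}|$, and therefore $4|E_{j+1}|\le|E_j|+2|E_{j+1}|$, as required. It follows that $|E_d|\le m/2^d<1$.
\end{proof}

\subsection{Generating properties}

Fix the hierarchy and routes of Lemma~\ref{lem:routing}. Write $\tau_S(u)$, $\sigma_S(a)$ and $\pi_S(a,u)$ for the walks in $H$ obtained from the corresponding paths of $\Gamma_S$ by replacing edges with routes. The family $\cB$ has three kinds of members.

\begin{itemize}
\item For each cluster $S$, it contains the images of the squares of $\Gamma_S$.
\item Let $S\ne S'$ be partner clusters. The nodes $(\alpha,S')$ form a tree in $\Gamma_S$, and the nodes $(\alpha,S)$ form a tree in $\Gamma_{S'}$. Both are the tree of prefixes of $T_S\cap T_{S'}$, and by Lemma~\ref{lem:prefix}(3) they have the same representatives. So each edge of this shared tree has two routes with the same ends. We put the closed walk that they form into $\cB$.
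\item Let $e=xy$ be a partner of $S$, with $x<y$. Exactly one edge between nodes $(\alpha,e)$ and $(\alpha^-,e)$ has a nontrivial route. It is the one where $\alpha$ is the shortest prefix of $y$ that is not a prefix of $x$. This route joins $x$ and $y$, and it equals $\pi_S(e,x)+\pi_S(e,y)$. We put the closed walk that it forms with $e$ into $\cB$.
\end{itemize}

The family $\cA_v$ consists of the walks $\tau_S(v)$ with $v\in T_S$, and the walks $\sigma_S(S')$ for partner clusters $S,S'$ that both contain $v$. In the second case, $v$ need not be a terminal.

\begin{lem}\label{lem:moves}
Each of the following is a sum of at most $3k^2$ members of $\cB$:
\begin{enumerate}
\item[(a)] $e+\tau_S(x)+\tau_S(y)$, if the edge $e=xy$ is a partner of $S$;
\item[(b)] $\tau_S(u)+\tau_{S'}(u)+\sigma_S(S')+\sigma_{S'}(S)$, if $u\in T_S\cap T_{S'}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a$ be a partner of $S$ and let $u\in U_a$. By Lemma~\ref{lem:prefix}(4) and Fact~\ref{fact:replace},
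\begin{equation}\label{eq:grid}
 \tau_S(u)+\sigma_S(a)+\pi_S(a,u)
\end{equation}
is the sum of the images of $k^2$ squares, since the fourth side of the grid has trivial routes.

For (a), add \eqref{eq:grid} for $(a,u)=(e,x)$ and for $(a,u)=(e,y)$. The term $\sigma_S(e)$ cancels. Then add the member $e+\pi_S(e,x)+\pi_S(e,y)$.

For (b), the sum is zero if $S=S'$. Otherwise add \eqref{eq:grid} for $S$ with partner $S'$, and for $S'$ with partner $S$. What remains to be added is $\pi_S(S',u)+\pi_{S'}(S,u)$. This is the sum of the $k$ members that belong to the edges of one path in the shared tree.
\end{proof}

Call the edge sets in Lemma~\ref{lem:moves} \emph{moves}. The point of (b) is that the last two terms do not depend on $u$. They cancel when both ends of a walk are transferred from $S'$ to $S$.

\begin{lem}\label{lem:induction}
Let $P$ be a light walk from $x$ to $y$ with $q\ge1$ edges, and let $i$ be the highest level of its edges. There is a cluster $S$ of level $i$ that contains all vertices of $P$. Moreover, $P+A+A'$ is a sum of at most $5q$ moves, where
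\begin{itemize}
\item $A$ is a sum of at most $2q$ members of $\cA_x$, and $A=\tau_S(x)$ if $x\in V_i$;
\item $A'$ is a sum of at most $2q$ members of $\cA_y$, and $A'=\tau_S(y)$ if $y\in V_i$.
\end{itemize}
\end{lem}

\begin{proof}
We have $i<d$ because $E_d=\emptyset$. The walk $P$ lies in the ball of radius $8k$ around $x$ in $H-E_{i+1}$ and visits $V_i$, so $S$ exists.

We use induction on $q$. Split $P$ into a walk $P_1$ from $x$ to $u$, an edge $e=uv$ of level $i$, and a walk $P_2$ from $v$ to $y$. Then $e$ is a partner of $S$, so one move turns $e$ into $\tau_S(u)+\tau_S(v)$. Let $q_1$ be the number of edges of $P_1$. We show that at most $5q_1+2$ moves turn $P_1$ into $A+\tau_S(u)$, with $A$ as in the statement. The same argument turns $P_2$ into $\tau_S(v)+A'$, and adding the three parts proves the lemma.

If $q_1=0$, then $x=u$ and we take $A=\tau_S(x)$. Otherwise induction gives a cluster $S'$ of some level $i'\le i$ that contains the vertices of $P_1$. Since $u\in V_i\subseteq V_{i'}$, at most $5q_1$ moves turn $P_1$ into $A_1+\tau_{S'}(u)$, where $A_1$ is a sum of at most $2q_1$ members of $\cA_x$. A move of type (b) at $u$ turns this into
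\[
 A_1+\sigma_S(S')+\sigma_{S'}(S)+\tau_S(u).
\]

\noindent{\bf Case 1:} $x\in V_i$. Then $x\in T_S\cap T_{S'}$ and $A_1=\tau_{S'}(x)$. A move of type (b) at $x$ gives $\tau_S(x)+\tau_S(u)$.

\medskip\noindent{\bf Case 2:} $x\notin V_i$. Put $A=A_1+\sigma_S(S')+\sigma_{S'}(S)$. Both clusters contain $x$, so $A$ is a sum of at most $2q_1+2\le2q$ members of $\cA_x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:light}]
Each route is used by at most $b+1$ members of the first kind and at most one other member. Apart from its occurrences in routes, an edge of $H$ is used by at most $\omega$ members of the third kind. Since the routes have small charge, so does $\cB$. Also $|\cA_v|\le\omega+\omega^2$. A member of $\cB$ consists of at most four routes, or of one route and one edge, so it has weight $O(k^3)$. A member of $\cA_v$ consists of $k$ routes, so it has weight $O(k^4)$. All edge weights are at least $1$, and (1) follows.

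A light walk has at most $8k$ edges. By Lemmas~\ref{lem:moves} and~\ref{lem:induction}, it is a sum of $O(k^3)$ members of $\cB$ and $O(k)$ members of $\cA_x\cup\cA_y$. This gives (2).

For (3), start the closed walk at an end $x$ of an edge of highest level. Then $A=A'=\tau_S(x)$ in Lemma~\ref{lem:induction}, and these two terms cancel.
\end{proof}

\subsection{The labels}\label{sec:labels}

We return to $G$. Let $H$ be the graph on $V$ that has one edge for each link of Lemma~\ref{lem:links}, with the same ends and the same length. We call the edges of $H$ links as well. For $x,y$ in the same component, fix a walk $W(x,y)$ in $H$ with at most $2k$ links and length at most $8k\dist_G(x,y)$.

\begin{cor}\label{cor:scales}
One can find in polynomial time families $\cB$ and $\cA_v$ in $H$ that satisfy Proposition~\ref{prop:light}(1) and the following. Every walk $P$ from $x$ to $y$ with at most $7k$ links is a sum of members of $\cB\cup\cA_x\cup\cA_y$ of total length $O(k^5)\,\ell(P)$. If $P$ is closed, then members of $\cB$ suffice.
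\end{cor}

\begin{proof}
For each power of two $R$ between $1$ and $14k\,\ell(E)$, give each link $g$ the weight $1+k\ell(g)/R$ and apply Proposition~\ref{prop:light}. Take the unions of the resulting families over these $O(\log n)$ values. Given a nontrivial walk $P$, choose $R$ with $\ell(P)\le R<2\ell(P)$. Then $P$ has weight at most $7k+k$, so it is light. Walks of total weight $O(k^6)$ have total length $O(k^5R)$.
\end{proof}

The \emph{record} of a link consists of an identifier, its two ends and its length. It takes $O(\log n)$ bits.

\begin{defn}
The label of a vertex $v$ consists of its identifier and the records of all links on members of $\cA_v$. The label of an edge $e$ of $G$ contains, for each link $g$ that passes through $e$,
\begin{itemize}
\item the record of $g$, with a mark;
\item the labels of the two ends of $g$; and
\item the records of all links on those members of $\cB$ that traverse $g$.
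\end{itemize}
\end{defn}

By Lemma~\ref{lem:links} and Corollary~\ref{cor:scales}, every label has small size.

Now consider a query $s,t,F$. Call a link \emph{broken} if it contains an edge of $F$, and \emph{intact} otherwise. The broken links are exactly those marked in the given labels, so the decoder can recognize them. It forms the \emph{auxiliary graph} $Q$ of all intact links whose records appear in the given labels, and returns $\delta=\dist_Q(s,t)$.

Call a vertex \emph{known} if it is $s$, $t$, or an end of a broken link. The decoder has the label of every known vertex.

\begin{lem}\label{lem:known}
If known vertices $x$ and $y$ are joined by a walk $P$ of at most $7k$ intact links, then $\dist_Q(x,y)\le O(k^5)\,\ell(P)$.
\end{lem}

\begin{proof}
Write $P$ as a sum by Corollary~\ref{cor:scales}, and apply Lemma~\ref{lem:detour} with $X$ the set of broken links. We obtain an $xy$-path of intact links. It lies in the union of the summands, so its length is $O(k^5)\,\ell(P)$. Each of its links lies on a member of $\cA_x\cup\cA_y$, or on a member of $\cB$ that traverses a broken link. All such links are recorded in the given labels, so the path lies in $Q$.
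\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All steps of the construction are deterministic and take polynomial time. The decoder sorts the records and runs Dijkstra's algorithm, which takes nearly linear time in the size of its input. Every intact link is a path of $G-F$, so $\delta\ge\dist_{G-F}(s,t)$.

For the upper bound, let $P$ be a shortest $st$-path in $G-F$. Put $v_0=s$. If $v_j\ne t$, let $v_{j+1}$ be the first vertex $v$ after $v_j$ on $P$ for which $W(v_j,v)$ has a broken link, or let $v_{j+1}=t$ if there is none. This ends with some $v_p=t$. Let $L_j$ be the length of $P$ between $v_j$ and $v_{j+1}$.

Let $u$ be the vertex just before $v_{j+1}$ on $P$. The walk $W(v_j,u)$ is intact, and so is the single edge $uv_{j+1}$. Hence $v_j$ and $v_{j+1}$ are joined by at most $2k+1$ intact links of total length at most $8kL_j$.

Next, each of $v_j$ and $v_{j+1}$ can reach a known vertex by at most $2k$ intact links of total length at most $8kL_j$. If $W(v_j,v_{j+1})$ has a broken link, follow this walk from either end until the first broken link. If it has none, then $v_{j+1}=t$ is known, and $v_j$ can use the whole walk.

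For each $j$, choose a shortest walk among all walks of at most $2k$ intact links from $v_j$ to a known vertex, and let $z_j$ be its end. Then $z_0=s$ and $z_p=t$. The walks chosen at $v_j$ and $v_{j+1}$ both have length at most $8kL_j$. So $z_j$ and $z_{j+1}$ are joined by at most $6k+1\le7k$ intact links of total length at most $24kL_j$. By Lemma~\ref{lem:known},
\[
 \delta\ \le\ \sum_{j<p}\dist_Q(z_j,z_{j+1})\ \le\ O(k^6)\sum_{j<p}L_j\ =\ O(k^6)\cdot\dist_{G-F}(s,t).\qedhere
\]
\end{proof}

\subsection{More consequences and questions}

The same closed walks generate the whole cycle space of $G$.

\begin{proof}[Proof of Theorem~\ref{thm:generate}]
Take $\cB$ from Corollary~\ref{cor:scales} and replace each link by its path in $G$. By Fact~\ref{fact:replace}, the result has small charge. An Eulerian subgraph is an edge-disjoint union of cycles, so it suffices to treat a cycle $C$.

View $C$ as a closed walk, and split it recursively into two subwalks with nearly equal numbers of edges until only single edges remain. The recursion has depth $O(\log n)$. To a single edge assign its link. To any other subwalk, with ends $x$ and $y$, assign $W(x,y)$. In particular, $C$ itself is assigned the trivial walk.

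Whenever a subwalk $P$ is split, the walks assigned to $P$ and to its two halves form a closed walk in $H$. It has at most $6k$ links and length at most $16k\,\ell(P)$. These closed walks sum to $C$, since the walk assigned to each intermediate subwalk occurs twice. Their total length is $O(k\log n)\,\ell(C)$. Now apply Corollary~\ref{cor:scales} to each of them.
\end{proof}

The labels also tolerate new edges.

\begin{cor}
Let $G'$ arise from $G$ by deleting any edge set $F$ and inserting any set $F'$ of new edges with given nonnegative lengths. Then $\dist_{G'}(s,t)$ can be estimated with stretch $O(k^6)$ from the labels of $s$, $t$, $F$ and the ends of $F'$.
\end{cor}

\begin{proof}
Form $Q$ from all given labels and add $F'$. Every edge of this graph stands for a path of the same length in $G'$. A shortest $st$-path of $G'$ consists of edges of $F'$ and of paths in $G-F$ between vertices whose labels are given. The proof of Theorem~\ref{thm:main} applies to each of these paths.
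\end{proof}

In our bound on the stretch, two factors $k$ come from the links, two from the grids, and two from the routes. The lower bound without failures accounts for only one.

\begin{op}
Do labels of $\Ot(n^{1/k})$ bits allow stretch $O(k)$ under any number of edge failures?
\end{op}

\section{Conclusion}\label{sec:conclusion}

We showed that approximate distance labels can survive any number of edge failures, with no dependence on that number in their size or stretch. The reason is that the cycle space has a generating set of small charge in which short cycles are short sums. Some further questions remain.

\begin{itemize}
\item We did not optimize the logarithmic factors. Do $O(\log^2n)$ bits, which suffice for connectivity \cite{LPS}, also suffice for polylogarithmic stretch?
\item The generating set in Theorem~\ref{thm:generate} is redundant, and passing to a basis may lengthen the sums. Does the theorem hold for a basis?
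\item A failed vertex can be handled by failing its edges, which multiplies its label size by its degree. Under $f$ vertex failures, is stretch $k^{O(1)}$ possible with $f^{O(1)}\cdot\Ot(n^{1/k})$ bits, whatever the degrees?
\end{itemize}

\end{document}
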